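\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ann}{Ann}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
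\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fw}{\mathfrak w}

\begin{document}
\title{On non-abelian Brumer and Brumer--Stark conjectures for arbitrary Galois groups and arbitrary sets of places}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K/k$ be a finite Galois extension of number fields with group $G$, and $S$ a finite set of places of $k$ containing the infinite ones. For CM-extensions with monomial group, Nomura deduced the weak non-abelian Brumer and Brumer--Stark conjectures from the abelian ones, without requiring $S$ to contain the ramified places. We prove an unconditional annihilation theorem for every $G$, every $S$ and every prime $p$, including $2$. Each ramified place omitted from $S$ enters through an explicit local ideal. It follows that $|N|\theta_S^T$ annihilates the ray class group modulo $T$ whenever $K^N/k$ is abelian and unramified outside $S$. For CM-extensions, the weak conjectures hold for all $S$, and the $p$-parts of Nickel's full conjectures hold as soon as $|S|\ge2$ and $S$ contains the primes whose ramification index is divisible by $p$. We also determine the Fitting invariant of the Selmer module for every $S$, which gives a non-abelian form of Kurihara's formula.
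\end{abstract}

\section{Introduction}

Let $K/k$ be a finite Galois extension of number fields with Galois group $G$. We denote by $S_\infty$ the set of infinite places of $k$ and by $S_{ram}$ the set of primes ramified in $K$, and we fix a finite set of places $S\supset S_\infty$. For a finite set $T$ of primes of $k$, let $K_T^\times$ be the group of elements congruent to $1$ modulo every prime above $T$, and let $Cl^T(K)$ be the corresponding ray class group. We always assume the following condition $Hyp(S,T)$:
\begin{itemize}
\item $T$ is disjoint from $S\cup S_{ram}$,
\item $K_T^\times$ is torsion free.
\end{itemize}
The values at $s=0$ of the Artin $L$-functions define a Stickelberger element $\theta_S^T$ in the center of $\Q[G]$. If $K/k$ is an abelian CM-extension and $S\supset S_{ram}$, the Brumer--Stark conjecture predicts that
\[
\theta_S^T\in\Ann_{\Z[G]}(Cl^T(K)).
\]
This was proved by Dasgupta and Kakde \cite{DK} away from $2$, and by Dasgupta, Kakde, Silliman and Wang \cite{DKSW} over $\Z$. The minus part of the equivariant Tamagawa number conjecture (ETNC) for abelian CM-extensions was then deduced in \cite{BBDS} away from $2$, and in \cite{DKS} over $\Z$.

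For general $G$, Nickel \cite{Ni11} formulated non-abelian Brumer and Brumer--Stark conjectures. He also gave weak versions, in which $\theta_S^T$ is multiplied by the central conductor $\fF(\Z[G])$ (see \S\ref{sec:conj}). All of them assume $S\supset S_{ram}$. For odd $p$, the $p$-parts of the full conjectures are known under Iwasawa-theoretic hypotheses \cite{Bu20,JN19}, and when the Sylow $p$-subgroups of $G$ are abelian (see \cite[\S1.2]{DKS}). The weak versions can be approached through the strong Stark conjecture for odd characters, for which see \cite{Ni24} and \cite[\S1.2]{DKS}. For nilpotent $G$ with commutator subgroup $G'$, Ellerbrock and Nickel \cite{EN} showed that $|G'|\theta_S^T$ annihilates $Cl^T(K)$ away from $2$, again for $S\supset S_{ram}$.

Less is known when ramified places are omitted from $S$. Burns and Johnston \cite{BJ} obtained a weak result at odd primes, assuming among other things that the inertia subgroups are normal. Nomura \cite{No} proved that, for monomial $G$, the abelian conjectures imply the weak conjectures for every $S$.

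In this paper we allow every $G$ and every $S$, and we replace $\fF(\Z[G])$ by a larger module which depends only on the decomposition and inertia data. The precise statement is Theorem \ref{thm:main}. It has the following two consequences.

\begin{thm}\label{thm:N}
Let $K/k$ be any finite Galois extension of number fields. Let $N$ be a normal subgroup of $G$ such that $K^N/k$ is abelian and unramified outside $S$. Then
\[
\fF(\Z[N])\,\theta_S^T\subset\Ann_{\Z[G]}(Cl^T(K)).
\]
In particular, $|N|\theta_S^T$ lies in $\Z[G]$ and annihilates $Cl^T(K)$.
\end{thm}

\begin{thm}\label{thm:conj}
Let $K/k$ be any Galois CM-extension.
\begin{description}
\item[(1)] The weak non-abelian Brumer and Brumer--Stark conjectures hold for every $S\supset S_\infty$.
\item[(2)] Let $p$ be any prime. If $|S|\ge2$ and $S$ contains every prime whose ramification index in $K/k$ is divisible by $p$, then the $p$-parts of the full conjectures hold.
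\item[(3)] If $S\supset S_{ram}$, the full conjectures hold over $\Z$.
\end{description}
\end{thm}

We also obtain an exact formula. Let $\Sel_S^T(K)$ be the Selmer module of \cite{BKS}. If $K/k$ is CM and $S=S_\infty$, its minus part away from $2$ is the dual of the minus part of $Cl^T(K)$.

\begin{thm}\label{thm:fitt}
For every $K/k$, $S$ and $p$ we have
\[
\Fitt^{\max}(\Z_p\otimes\Sel_S^T(K))=\theta_S^T\,\cU_S,
\]
where $\cU_S$ is the non-commutative Sinnott module defined in \S\ref{sec:fitt}.
\end{thm}

\begin{rem}\
\begin{enumerate}
\item For $N=1$, Theorem \ref{thm:N} is the abelian Brumer--Stark theorem. For $N=G$, it is Nomura's annihilation statement with no hypothesis on $G$. For $N=G'$, it extends the annihilation result of \cite{EN} for class groups to all $G$ and to the prime $2$, and $S$ only has to contain the primes ramified in the maximal abelian subextension.
\item The ramification condition in Theorem \ref{thm:conj} (2) cannot be dropped (Proposition \ref{prop:sharp}). We do not know whether the module in Theorem \ref{thm:main} is the largest possible one for given local data.
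\item For abelian CM-extensions, odd $p$ and $S=S_\infty$, Theorem \ref{thm:fitt} recovers the conjecture of Kurihara proved in \cite{DK}. In general it shows that $\theta_S^T\cU_S$ lies in the integrality ring; compare the conjecture on Sinnott--Kurihara modules in \cite{Ni16}.
\end{enumerate}
\end{rem}

The proofs rest on a matrix whose reduced norm is $\theta_S^T$ and whose columns lie in local ideals. We construct it in \S\ref{sec:pres}, up to a factor $f$ in the reduced norm. The construction follows the use of inertial lattices by Ritter and Weiss \cite{RW96}, Greither \cite{Gr} and Kurihara \cite{Ku}. In \S\ref{sec:red} we remove $f$ by deducing the minus part of the ETNC for arbitrary $G$, including its $2$-part, from the abelian case \cite{DKS}.

That deduction uses congruences of the type introduced by Ritter and Weiss \cite{RW08,RW11} and Kakde \cite{Ka}. Those authors need Iwasawa's $\mu$-invariant to vanish in order to divide one congruence by another. Instead, we replace the cyclotomic tower by cyclic extensions of large degree in which a certain class group has bounded rank. The idea of enlarging $K$ so that a zero divisor can be cancelled comes from \cite{BBDS,DKS}, and the auxiliary primes are chosen as in the theory of Kolyvagin systems \cite{MR}.

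\section*{Notations}
The center of a ring $\Lambda$ is $\zeta(\Lambda)$. Elements of free left modules are row vectors, and matrices act on the right. We write $\Q\otimes K^\times$ additively. Throughout, $p$ is an arbitrary prime and an isomorphism $\C\cong\C_p$ is fixed.

\section{Preliminaries}

\subsection{Reduced norms and conductors}
For $y\in\zeta(\C_p[G])$ and an irreducible character $\chi$, let $y(\chi)$ be the scalar by which $y$ acts in the representation $\rho_\chi$. We extend this by $y(\chi+\chi')=y(\chi)y(\chi')$. The \emph{restriction} of $y$ to a subgroup is $\psi\mapsto y(\Ind\psi)$. Its \emph{deflation} to a quotient is obtained by evaluating on inflated characters.

For a square matrix $M$ over $\Q[G]$ or $\Q_p[G]$, the reduced norm $\nr(M)$ and the generalized adjoint $M^*$ of \cite[\S3.6]{JN13} are characterized as follows: for irreducible $\chi$ we have $\nr(M)(\chi)=\det\rho_\chi(M)$, and $\rho_\chi(M^*)$ is the adjugate of $\rho_\chi(M)$. Hence
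\[
MM^*=M^*M=\nr(M),\qquad (MM')^*=M'^*M^*,
\]
and the first block of $\diag(M,M')^*$ is $\nr(M')M^*$.

Let $\fo$ be $\Z$ or $\Z_p$, and let $\Lambda'$ be a maximal order containing $\fo[G]$. With $M$ running over all square matrices over $\fo[G]$, we put
\begin{align*}
\cI(\fo[G])&=\langle\nr(M)\rangle_{\zeta(\fo[G])},\\
\cH(\fo[G])&=\{x\in\zeta(\fo[G])\mid xM^*\text{ has entries in $\fo[G]$ for all $M$}\},\\
\fF(\fo[G])&=\{x\in\zeta(\Lambda')\mid x\Lambda'\subset\fo[G]\}.
\end{align*}
A matrix over $\Lambda'$ has its reduced norm in $\zeta(\Lambda')$ and its adjoint over $\Lambda'$. Thus $\fF\subset\cH$. By Jacobinski's formula \cite[Theorem 27.13]{CR}, $\fF(\fo[G])$ is independent of $\Lambda'$ and contains $|G|$. By continuity, $\cH(\Z[G])\subset\cH(\Z_p[G])$ and $\cI(\Z_p[G])=\Z_p\otimes\cI(\Z[G])$. Since $\Z_p[G]$ is semilocal, units of its quotient rings lift, and $\nr(GL_d(\Z_p[G]))=\nr(\Z_p[G]^\times)$.

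\subsection{Stickelberger elements}
For each place $v$ of $k$ we fix a place $w$ of $K$ above it, with decomposition group $G_v$. For finite $v$, let $I_v$ be the inertia group and $\phi_v$ a Frobenius element, and put
\[
N_{I_v}=\sum_{g\in I_v}g,\qquad e_v=N_{I_v}/|I_v|,\qquad a_v=1-\phi_v^{-1}(1-e_v).
\]
For a subgroup $U$, let $J(U)$ be the left ideal of $\Z_p[G]$ generated by all $g-1$ with $g\in U$.

Let $Y_v$ be the free abelian group on the places above $v$, and $X_S$ the degree zero subgroup of $\bigoplus_{v\in S}Y_v$. Let $E_S$ be the group of $S$-units of $K$, and $E_S^T=E_S\cap K_T^\times$. We define elements of $\zeta(\Q[G])$ by
\[
\theta_S(\chi)=L_S(0,\overline\chi),\qquad
\delta_T=\prod_{v\in T}\nr(1-Nv\,\phi_v^{-1}),\qquad
\theta_S^T=\delta_T\theta_S .
\]
For irreducible $\chi$, the value $\theta_S^T(\chi)$ vanishes exactly when $\chi$ occurs in $\C\otimes E_S\cong\C\otimes X_S$ \cite[I.3.4]{Ta}. So if $\theta_S^T(\chi)\ne0$, then $\chi$ is trivial or \emph{totally odd}. The latter means that $k$ is totally real and all complex conjugations act as $-1$.

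\subsection{A matrix attached to $S$}\label{sec:pres}
Let $\Sigma\supset S_\infty\cup S_{ram}$ be a finite set disjoint from $T$. Let $\cC_K$ be the complex $R\Gamma_T((\mathcal O_{K,\Sigma})_{\mathcal W},\mathbb G_m)$ of \cite[\S2]{BKS}. We use the following standard properties.
\begin{description}
\item[(C1)] $\cC_K$ is a perfect complex of $\Z[G]$-modules, acyclic outside degrees $0$ and $1$. We have $H^0=E_\Sigma^T$, and $H^1=\nabla(K)$ sits in an exact sequence $0\to Cl_\Sigma^T(K)\to\nabla(K)\to X_\Sigma\to0$.
\item[(C2)] $\cC_K$ is compatible with restriction to subgroups. For a normal subgroup $N$ we have $\Z[G/N]\otimes^{\mathbb L}_{\Z[G]}\cC_K\cong\cC_{K^N}$, compatibly with the norm on units and the projection on $X_\Sigma$.
\item[(C3)] For finite $v\in\Sigma$ there is a morphism from $\cC_K$ to the complex $[\Z[G]e_v\to\Z[G]e_v]$ given by right multiplication by $1-\phi_v^{-1}$. On $H^0$ it is $u\mapsto\sum_{g\in G/I_v}\ord_{gw}(u)ge_v$. On $H^1$ it is the projection to $Y_v$, with $e_v$ corresponding to $w$.
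\end{description}
For unramified $v$, the morphism in (C3) belongs to the exact triangle comparing $\Sigma$ with $\Sigma\setminus\{v\}$. For ramified $v$, apply this to $K^{I_v}/K^{G_v}$, compose with $\cC_K\to\cC_{K^{I_v}}$, and use the adjunction between restriction and coinduction. Compare \cite[\S3]{RW96}.

As $E_\Sigma^T$ is torsion free and $\Q\otimes H^0\cong\Q\otimes H^1$, we can represent $\Z_p\otimes\cC_K$ by a map $h:F^0\to F^1$ of free $\Z_p[G]$-modules of the same rank. We choose bases and regard $h$ as a matrix. Let $\tilde\lambda:\C_p\otimes F^0\to\C_p\otimes F^1$ be an equivariant map which vanishes on a complement of $\ker h$ and induces the regulator $u\mapsto-\sum_{w'}\log|u|_{w'}w'$ from $\ker h$ to the cokernel of $h$. Let $\theta^*(\chi)$ be $\delta_T(\chi)$ times the leading term of $L_\Sigma(s,\overline\chi)$ at $0$, and put
\[
f=\theta^*/\nr(h+\tilde\lambda)\in\zeta(\C_p[G])^\times .
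\]
The class of $f$ modulo $\nr(\Z_p[G]^\times)$ is the obstruction to the $p$-part of the ETNC; see \cite{BF,Bu01}, and \cite[\S3]{BKS} and \cite{Bu20} for the $T$-modified form. We need two facts about it.
\begin{description}
\item[(C4)] The class of $f$ is independent of $\Sigma$, $T$ and all other choices. It is compatible with restriction and deflation. By the class number formula, $f(1)\in\Z_p^\times$ for the trivial character $1$.
\item[(C5)] If $K/k$ is an abelian CM-extension with complex conjugation $j$, then $f$ agrees on the odd characters with a unit of $\Z_p[G]/(1+j)$. This is \cite[Theorem 1 and \S1.1]{DKS}, and it includes $p=2$.
\end{description}

\begin{prop}\label{prop:pres}
Let $S\subset\Sigma$ and $v_0\in S$. We can choose $h$, with distinct coordinates $y\mapsto y_v$ on $F^1$ for $v\in\Sigma\setminus\{v_0\}$, and a square matrix $h_S$ over $\Q_p[G]$, such that the following hold.
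\begin{description}
\item[(1)] For $v\ne v_0$, the map $F^1\to\Z_p\otimes Y_v$ is $y\mapsto y_vw$. Hence the corresponding column $h_v$ of $h$ has entries in $J(G_v)$.
\item[(2)] $h_S$ is obtained from $h$ by replacing $h_v$, for $v\in\Sigma\setminus S$, by a column $m_v$ with entries in $J(I_v)+\Z_p[G]a_v$. We have
\[
h_v=m_v(1-\phi_v^{-1}e_v),\qquad um_v=\sum_{g\in G/I_v}\ord_{gw}(u)ge_v\quad(u\in E_\Sigma^T).
\]
\item[(3)] $\theta_S^T=f\cdot\nr(h_S)$.
\end{description}
\end{prop}

\begin{proof}
For finite $v\ne v_0$, represent (C3) by a chain map with components $s_v:F^0\to\Z_p[G]e_v$ and $\pi_v:F^1\to\Z_p[G]e_v$. For infinite $v\neq v_0$, let $\pi_v:F^1\to\Z_p\otimes Y_v$ be the projection.

For each finite $v\ne v_0$, add an acyclic summand $[\Z_p[G]=\Z_p[G]]$ on which $s_v(1)=e_v$ and $\pi_v(1)=e_v(1-\phi_v^{-1})$. Since $X_\Sigma\to\bigoplus_{v\ne v_0}Y_v$ is onto, $(\pi_v)_{v\ne v_0}$ is now onto. Two surjections from free modules onto the same module become isomorphic after adding free summands which map to zero. So, after adding a further acyclic summand, we can choose a basis of $F^1$ with $\pi_v(y)=y_ve_v$ for finite $v$ and $\pi_v(y)=y_vw$ for infinite $v$. This gives (1).

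Regard $s_v$ as a column. Then $h_ve_v=s_v(1-\phi_v^{-1})$. Put $m_v=h_v(1-e_v)+s_v$. The two formulas in (2) follow, because $e_v$ commutes with $\phi_v$. If $s_v=\tilde se_v$ with $\tilde s$ integral, then $r=h_v-\tilde s(1-\phi_v^{-1})$ satisfies $re_v=0$. So $r$ has entries in $J(I_v)$, and $m_v=r+\tilde sa_v$. This proves (2).

By (2), the kernel of $h_S$ on $\Q_p\otimes F^0$ is $\Q_p\otimes E_S$. So both sides of (3) vanish at the characters occurring in $E_S$. Consider the isotypic component of any other irreducible character. There $h_S$ is invertible and $X_\Sigma$ is identified with $\bigoplus_{v\in\Sigma\setminus S}Y_v$.

We have $h=h_SD$, where $D$ is diagonal with entry $1-\phi_v^{-1}e_v$ at $v\in\Sigma\setminus S$ and $1$ elsewhere. Let $D'$ be diagonal with entry $(\log Nv)|G_v|^{-1}\sum_{g\in G_v}g$ at these $v$ and $0$ elsewhere. For $u\in E_\Sigma^T$, the image of $uh_SD'$ in $Y_v$ is $\sum_{w'\mid v}\ord_{w'}(u)\log(Nw')w'$. So we may take $\tilde\lambda=h_SD'$. Then $\nr(h+\tilde\lambda)=\nr(h_S)\nr(D+D')$, and $\nr(D+D')$ is the leading term at $0$ of $\prod_{v\in\Sigma\setminus S}\nr(1-Nv^{-s}\phi_v^{-1}e_v)$. This proves (3).
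\end{proof}

\section{Statements of the conjectures}\label{sec:conj}
We recall the conjectures of \cite{Ni11}, allowing any $S\supset S_\infty$ as in \cite{No}. Let $K/k$ be a CM-extension with complex conjugation $j$. Put $\omega_K=\nr(|\mu(K)|)$ and $\theta_S^-=\frac{1-j}2\theta_S$. If $|S|\ge2$ then $\theta_S^-=\theta_S$. Otherwise $k=\Q$, and we have removed the trivial component, as is done in \cite{No}.

An element $\alpha\in K^\times$ is an \emph{anti-unit} if $\alpha^{1+j}=1$. We denote by $S_\alpha$ the set of primes of $k$ below the primes dividing $(\alpha)$.

\begin{conj}[The non-abelian Brumer conjecture]\label{conj:B}
If $Hyp(S,T)$ holds, then
\begin{itemize}
\item $\delta_T\theta_S^-\in\cI(\Z[G])$,
\item $x\delta_T\theta_S^-$ annihilates $Cl(K)$ for every $x\in\cH(\Z[G])$.
\end{itemize}
\end{conj}

\begin{conj}[The non-abelian Brumer--Stark conjecture]\label{conj:BS}
We have $\omega_K\theta_S^-\in\cI(\Z[G])$. For every $x\in\cH(\Z[G])$ and every fractional ideal $\fA$ of $K$, there is an anti-unit $\alpha$ such that
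\begin{itemize}
\item $\fA^{x\omega_K\theta_S^-}=(\alpha)$,
\item whenever $Hyp(S\cup S_\alpha,T)$ holds, some $\alpha_T\in E^T_{S_\infty\cup S_\alpha}$ satisfies $\alpha^{z\delta_T}=\alpha_T^{z\omega_K}$ for all $z\in\cH(\Z[G])$.
\end{itemize}
\end{conj}

The \emph{weak} conjectures are obtained by replacing $\cI(\Z[G])$ with $\zeta(\Lambda')$ and $\cH(\Z[G])$ with $\fF(\Z[G])$. The \emph{$p$-parts} are obtained by tensoring all groups and orders with $\Z_p$.

\section{Reduction to abelian subextensions}\label{sec:red}
In this section we remove the factor $f$ from Proposition \ref{prop:pres} (3).

\begin{thm}\label{thm:etnc}
For any finite Galois extension $K/k$ there is $u\in\Z_p[G]^\times$ such that $f(\chi)=\nr(u)(\chi)$ whenever $\chi$ is trivial or totally odd. Hence, after a change of basis in $F^0$, we have $\theta_S^T=\nr(h_S)$.
\end{thm}

If there is no totally odd character, take $u=f(1)$. Otherwise the totally odd characters are the odd characters of a CM-subextension, so by (C4) we may assume that $K/k$ is CM. The trivial character can then be ignored. Indeed, for any $c\in\Z_p^\times$ the unit $1+\frac{c-1}2(1+j)$ has reduced norm $1$ at odd characters and $c$ at the trivial one.

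By (C4) we may also assume $\sqrt{-1}\in K$. Then $G=H\times\langle j\rangle$ with $H\cong\Gal(K^+/k)$. Let $\varepsilon$ be the quadratic character of $k(\sqrt{-1})/k$, and put $n=[k:\Q]$. \emph{For the rest of this section, $f$ denotes the function $\chi\mapsto f(\chi\varepsilon)$ on characters of $H$.} We must show that $f\in\nr(\Z_p[H]^\times)$.

For $y\in\zeta(\C_p[H])$ and a subgroup $U$, define $y_U\in\C_p[U^{ab}]$ by $\psi(y_U)=y(\Ind_U^H\psi)$ for all linear characters $\psi$ of $U$. By (C4) and (C5),
\begin{equation}\label{eq:ab}
f_U\in\Z_p[U^{ab}]^\times\quad\text{for every subgroup $U$ of $H$.}
\end{equation}
By Brauer induction, $f$ is therefore Galois equivariant and its values are units of $\overline\Z_p$.

\subsection{A ring of congruences}
Let a finite group $Q$ act on a finite abelian group $A$. Put $\cG=\prod_V\Z_p[A]$, where $V$ runs over the subgroups of $Q$. A finite $Q$-set $X$ with an equivariant map $a:X\to A$ defines the element
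\[
[X]=\Bigl(\sum_{x\in X^V}a(x)\Bigr)_V\in\cG .
\]
Let $\cB=\cB(Q,A)$ be the $\Z_p$-span of these elements; it is the image of a crossed Burnside ring. Taking products of $Q$-sets shows that $\cB$ is a closed subring of $\cG$. It is functorial in $A$, and $\cB(Q,A\times\Delta)=\cB[\Delta]$ if $Q$ acts trivially on $\Delta$.

\begin{lem}\label{lem:B}\
\begin{description}
\item[(1)] If $c:X\to\Z_p$ is $Q$-invariant and $Q_x$ is the stabilizer of $x$, then $\bigl(\sum_{x\in X^V}c(x)^{[Q_x:V]}a(x)\bigr)_V\in\cB$.
\item[(2)] If $y\in\cB$ and $y_V=0$ for all $V\ne1$, then $y_1\in\Tr_Q\Z_p[A]$.
\item[(3)] Suppose that $Q$ is a $p$-group acting trivially on the prime-to-$p$ part of $A$. Then every maximal ideal of $\cB$ is the kernel of $y\mapsto\chi(y_Q)$ for some character $\chi:A\to\overline\F_p^\times$.
\end{description}
\end{lem}

\begin{proof}
(1) We may assume that $X=Qx_0$ and, by continuity, that $c$ is a positive integer. Use the $Q$-set of pairs consisting of $x\in X$ and a map $\{g\mid gx_0=x\}\to\{1,\dots,c\}$.

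(2) Let $\mu$ be the M\"obius function of the subgroup lattice. Then $\sum_V\mu(1,V)[X]_V$ is the sum of $a(x)$ over the $x$ with trivial stabilizer, which is a trace.

(3) As $\cG$ is integral over $\cB$, every maximal ideal is the kernel of some map $y\mapsto\chi(y_V)$. The function $\chi\circ a$ is constant on orbits, and nontrivial $V$-orbits have length divisible by $p$. So $\chi(y_V)=\chi(y_1)$ for all $V$.
\end{proof}

Now let $A$ be an abelian normal subgroup of $H$, and $Q=H/A$. For $V=U/A$ let $\ver:U^{ab}\to A$ be the transfer. For central $y$ put $\tau(y)=(\ver y_U)_V$. The map $\tau$ is multiplicative. The next two lemmas are versions, valid for every $p$, of the M\"obius--Wall congruences of \cite{RW11}.

\begin{lem}\label{lem:det}
We have $\tau(\nr M)\in\cB$ for every square matrix $M$ over $\Z_p[H]$.
\end{lem}

\begin{proof}
By continuity we may assume that every entry of $-M$ is a sum of elements of $H$, with repetitions allowed. Let $d$ be the size of $M$. Form a directed graph $\mathcal X$ on $H\times\{1,\dots,d\}$, with an edge $(x,i)\to(xg,i')$ for each $x\in H$ and each summand $g$ of $-M_{ii'}$. The group $H$ acts freely on $\mathcal X$ from the left.

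A directed cycle of $U\backslash\mathcal X$ lifts to a path from some vertex $\xi$ to $u\xi$ with $u\in U$. We call the image of $u$ in $U^{ab}$ its holonomy. A \emph{cover} is a set of disjoint directed cycles containing all vertices, and its holonomy is the product of those of its cycles.

The element $(\nr M)_U$ is the determinant of $M$ on $\Z_p[U^{ab}]\otimes_{\Z_p[U]}\Z_p[H]^d$. By the Leibniz formula, it is the value at $c=-1$ of
\[
P_U(c)=\sum_{\text{covers of }U\backslash\mathcal X}c^{\text{number of cycles}}\cdot\text{holonomy}.
\]

For a positive integer $c$, let $X$ be the $Q$-set of covers of $A\backslash\mathcal X$ whose cycles are colored with $c$ colors. Let $a$ be the holonomy, which is equivariant. The elements of $X^V$ are the inverse images of the colored covers of $U\backslash\mathcal X$.

The inverse image of a cycle with holonomy $u$ consists of one cycle for each $\langle u\rangle$-orbit on $A\backslash U$. The orbit of $Ax$, of length $l$, gives holonomy $xu^lx^{-1}$, and the product of these elements is $\ver(u)$. Hence $(\ver P_U(c))_V=[X]\in\cB$. Now let $c$ tend to $-1$ in $\Z_p$.
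\end{proof}

Suppose that $\Sigma$ also contains the primes above $2p$. Define $\Theta\in\zeta(\Q[H])$ by
\[
\Theta(\chi)=2^{-n\chi(1)}L_\Sigma(0,\varepsilon\overline\chi).
\]
Put $k_U=(K^+)^U$ and $n_U=[k_U:\Q]=n[Q:V]$.

\begin{lem}\label{lem:eis}
There is an integer $N_0$ with the following property. Let $b\equiv1\pmod4$ be positive and prime to $N_0$, and let $\sigma_b\in A$ be the Artin symbol of $b\mathcal O_{k_A}$. Put $\beta_b=(1-b^{n_U}\sigma_b^{-1})_V$. Then $\beta_b\in\cB$ and $\beta_b\,\tau(\Theta)\in\cB$.
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{lem:B} (1), since $Q$ fixes $\sigma_b$.

Consider the pairs $(\nu,\fa)$, where $\fa$ is an integral ideal of $k_U$ prime to $\Sigma$ and $\nu\in\fa$ is totally positive. Let $\sigma_\fa\in U^{ab}$ be the Artin symbol, put $\varepsilon(\fa)=(-1)^{(N\fa-1)/2}$, and set
\[
\mathcal E_V=\ver(\Theta_U)+\sum_{(\nu,\fa)}\varepsilon(\fa)\ver(\sigma_\fa)^{-1}q^{\Tr_{k_A/\Q}\nu}\in\Q[A][[q]].
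\]

For a character $\psi$ of $A$, the character $\eta=\varepsilon\cdot(\psi\circ\ver)^{-1}$ of $k_U$ is totally odd. We give it a modulus divisible by exactly the primes above $\Sigma$. As this modulus is nontrivial, the Hilbert Eisenstein series of weight one and character $\eta$ has the expansion
\[
2^{-n_U}L_\Sigma(0,\eta)+\sum_{(\nu,\fa)}\eta(\fa)e^{2\pi i\Tr(\nu z)};
\]
see \cite[\S6]{DR} or \cite[Proposition 2.1]{DDP}. Its value at $(|V|z,\dots,|V|z)$ is $\psi(\mathcal E_V)$. So $\psi(\mathcal E_V)$ is an elliptic modular form of weight $n_U$ with character $b\mapsto\eta(b\mathcal O_{k_U})$. Take a common level $N_0$ divisible by the primes below $\Sigma$. Then $\mathcal E_V|\langle b\rangle=\sigma_b^{-1}\mathcal E_V$.

For $m\ge1$, let $X$ be the finite $Q$-set of pairs $(\nu,\mathfrak b)$ for $k_A$ with $\Tr_{k_A/\Q}\nu=m$, and put $a(\nu,\mathfrak b)=\sigma_{\mathfrak b}^{-1}$. Since $k_A/k$ is unramified outside $\Sigma$, the elements of $X^V$ are the pairs $x=(\nu,\fa\mathcal O_{k_A})$ coming from $k_U$. For these, $a(x)=\ver(\sigma_\fa)^{-1}$. If $\fa_x$ is the corresponding ideal of the fixed field of $Q_x$, then $\varepsilon(\fa)=\varepsilon(\fa_x)^{[Q_x:V]}$. By Lemma \ref{lem:B} (1), every non-constant coefficient of $(\mathcal E_V)_V$ lies in $\cB$.

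We now use the $q$-expansion principle \cite[(0.3)]{DR} for the field $\Q$, which holds for every $p$. Let $g_i$ be finitely many forms of weights $k_i$ on $\Gamma_1(N_0)$ with rational expansions. If the non-constant coefficients of $\sum g_i$ are $p$-integral, then so is the constant term of $\sum(g_i-b^{k_i}g_i|\langle b\rangle)$.

Apply this to $\ell((\mathcal E_V)_V)$, where $\ell:\prod_V\Q[A]\to\Q$ is any linear form which is $p$-integral on all the elements $[X]$. It shows that $\ell(\beta_b\tau(\Theta))$ is $p$-integral. As this holds for all such $\ell$, the second claim follows.
\end{proof}

\subsection{Auxiliary cyclic extensions}
Let $k_\infty/k$ be the cyclotomic $\Z_p$-extension, $k_c$ its $c$-th layer, $\Gamma=\Gal(k_\infty/k)$ and $\Gamma_c=\Gal(k_\infty/k_c)$. Let $W$ be a one-dimensional representation of $\Gal(\overline k/k)$ over a finite field $\F$ of characteristic $p$, unramified outside $\Sigma$. For a finite extension $L/k$ and $\Sigma'\supset\Sigma$, let $\cS(L,\Sigma')$ be the space of classes in $H^1(L,W)$ which are unramified outside $\Sigma'$ and trivial at the finite places above $\Sigma'$.

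\begin{prop}\label{prop:aux}
Suppose that $\Sigma$ contains the places above $p\infty$ and that $\mathcal O_{k,\Sigma}$ is principal. Fix $c_0\ge1$. There is a constant $B$ such that, for every large $m$, there are a totally real cyclic extension $k'/k$ of degree $p^m$ and a finite set $R$ of primes outside $\Sigma\cup T$ with the following properties:
\begin{itemize}
\item $k'$ contains $k_{c_0}$, and $k'/k$ is unramified outside $\Sigma\cup R$;
\item $k'$ has at most $B$ finite places above $\Sigma\cup R\cup T$;
\item $\dim_\F\cS(k',\Sigma\cup R)\le B$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: comparison of coranks.} Let $s$ be the number of finite places of $k_\infty$ above $\Sigma$, and $W^*=\Hom_\F(W,\F)(1)$. Put $\cS_c=\cS(k_c,\Sigma)$. Its dual Selmer group $\cS_c^*$ consists of the classes in $H^1(k_c,W^*)$ which are unramified outside $\Sigma$ and trivial at the infinite places. We have $|H^1(\mathbb R,W)|\le|H^0(\mathbb R,W)|$, so the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} gives
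\[
\dim\cS_c\le\dim\cS_c^*+1 .
\]

Let $\cS_\infty$ and $\cS_\infty^*$ be the direct limits. By inflation-restriction, the maps $\cS_c\to\cS_\infty^{\Gamma_c}$ and $\cS_c^*\to(\cS_\infty^*)^{\Gamma_c}$ have kernels of dimension at most $1$. The first has cokernel of dimension at most $s$. The second is onto, since the infinite places split in $k_\infty$.

Hence $Z=\Hom_\F(\cS_\infty,W)$ and $Z^*=\Hom_\F(\cS_\infty^*,W^*)$ are finitely generated over $\F[[\Gamma]]=\F[[t]]$. If $r$ and $r^*$ are their ranks, then $\dim\cS_c=rp^c+O(1)$ and $\dim\cS_c^*=r^*p^c+O(1)$. Therefore $r\le r^*$.

\emph{Step 2: choice of Frobenius elements.} Let $L_\infty$ be obtained from the splitting field of $W$ by adjoining all $p$-power roots of all elements of $\mathcal O_{k,\Sigma}^\times$. The group $\Gal(L_\infty/k_\infty)$ is a compact $p$-adic Lie group, so it is topologically finitely generated. Thus only finitely many classes of $\cS_\infty$ and $\cS_\infty^*$ vanish over $L_\infty$.

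Evaluation of classes gives homomorphisms from $\Gal(\overline k/L_\infty)$ to $Z$ and to $Z^*$. By the last remark, their images span these modules over $\F((t))$. A group is not the union of two proper subgroups. So we can choose inductively $\sigma_1,\dots,\sigma_r\in\Gal(\overline k/L_\infty)$ whose images are linearly independent over $\F[[t]]$ both in $Z$ and in $Z^*$.

Dually, the rule $x\mapsto(\gamma\mapsto(\gamma x)(\sigma_i))_i$ defines a map $\cS_\infty\to\Map(\Gamma,W)^r$ with finite kernel and a surjection $\cS_\infty^*\to\Map(\Gamma,W^*)^r$, where $\Map$ denotes continuous maps. At level $c$ we obtain
\[
\mathrm{ev}_c:\cS_c\to\Map(\Gamma/\Gamma_c,W)^r,\qquad
\mathrm{ev}_c^*:\cS_c^*\to\Map(\Gamma/\Gamma_c,W^*)^r .
\]
The kernel of $\mathrm{ev}_c$ has bounded dimension. So has the cokernel of $\mathrm{ev}_c^*$, because its dual embeds in the torsion submodule of $Z^*/\F[[t]]^r$. Let $B_1$ bound both dimensions for all $c$. Fix $c\ge c_0$ such that $p^c>2B_1+s+1$ and no prime of $T$ splits completely in $k_c$.

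\emph{Step 3: construction of $k'$.} Let $m>c$. Take a finite Galois extension of $k$ over which all classes of $\cS_c$ and $\cS_c^*$ vanish, and which contains
\[
k_c\bigl(W,\ \mu_{p^m},\ (\mathcal O_{k,\Sigma}^\times)^{1/p^m}\bigr).
\]
Choose distinct primes $q_i\notin\Sigma\cup T$ with Frobenius element $\sigma_i$ in this extension, and put $R=\{q_1,\dots,q_r\}$. These primes split completely in the displayed field. The maps $\mathrm{ev}_c$ and $\mathrm{ev}_c^*$ are identified with localization to the unramified cohomology at the primes of $k_c$ above $R$.

The group $(\mathcal O_k/q_i)^\times/\mathcal O_{k,\Sigma}^\times$ has a quotient $\Z/p^m$, and $\mathcal O_{k,\Sigma}$ is principal. By class field theory there is $\psi_i:\Gal(\overline k/k)\to\Z/p^m$ which is onto on inertia at $q_i$, unramified elsewhere, and locally trivial at all places of $\Sigma$. Let $\kappa:\Gal(\overline k/k)\to\Z/p^m$ cut out $k_m$, and let $k'$ be the field cut out by
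\[
\kappa+p^c(\psi_1+\dots+\psi_r).
\]
Then $k'$ is totally real and cyclic of degree $p^m$, and it contains $k_c$. The extension $k'/k_c$ is totally ramified above $R$. The field $k'$ has at most $s$ finite places above $\Sigma$, and at most $p^c$ above each prime of $R\cup T$.

\emph{Step 4: the bound.} Put $\cS'=\cS(k',\Sigma\cup R)$. Let $\cS''$ be the space of classes over $k_c$, unramified outside $\Sigma\cup R$, which restrict into $\cS'$. By inflation-restriction, the invariants of $\cS'$ under $\Gal(k'/k_c)$ have dimension at most $\dim\cS''+1$.

The classes of $\cS''$ which are trivial at the finite places above $\Sigma$ form a subspace of codimension at most $s$. By the Greenberg--Wiles formula, allowing ramification above $R$ increases the dimension of $\cS_c$ by that of the cokernel of $\mathrm{ev}_c^*$. So $\cS''\cap\cS_c$ has codimension at most $s+B_1$ in $\cS''$. Finally, $\cS''\cap\cS_c\subset\ker\mathrm{ev}_c$, because an unramified character which becomes trivial over a totally ramified extension is trivial.

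Write $1+t$ for a generator of $\Gal(k'/k)$. We have shown that the kernel of $t^{p^c}$ on $\cS'$ has dimension at most $2B_1+s+1<p^c$. The kernels of the powers of $t$ increase strictly until they reach $\cS'$. Hence this kernel is all of $\cS'$.
\end{proof}

\subsection{Congruences for $f$}
We call $H$ \emph{$p$-elementary} if $H=C\times P$, where $C$ is cyclic of order prime to $p$ and $P$ is a $p$-group.

\begin{prop}\label{prop:cong}
Let $H=C\times P$ be $p$-elementary, and let $A\supset C$ be an abelian normal subgroup. Then $\tau(f)\in\cB$.
\end{prop}

\begin{proof}
By (\ref{eq:ab}), $\tau(f)\in\cG$. Fix $\nu\ge1$ and a maximal ideal $\mathfrak m$ of $\cB$. It suffices to show that $\tau(f)$ vanishes in the finite module
\[
\mathcal D=\bigl(\cG/(\cB+p^\nu\cG)\bigr)_{\mathfrak m}.
\]
By Lemma \ref{lem:det}, this property depends only on the class of $f$ modulo $\nr(\Z_p[H]^\times)$. Let $\chi:A\to\F^\times$ correspond to $\mathfrak m$ as in Lemma \ref{lem:B} (3), with $\F$ finite. We extend $\chi$ to $H$ trivially on $P$.

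\emph{Step 1: enlarging the field.} Choose $\Sigma$ containing the primes above $2p$, with $\mathcal O_{k,\Sigma}$ principal. Let $T$ consist of two primes of different residue characteristics.

We shall use positive integers $b\equiv1+4p\pmod{4p^2}$. The Artin symbol of $b\mathcal O_{k_A}$ acts on $\mu_{p^\infty}$ through $b^{n_A}$, and the $p$-adic valuation of $b^{n_A}-1$ is finite and independent of $b$. So we can fix $c_0$ such that this symbol is nontrivial on $k_{c_0}$ for all such $b$.

Apply Proposition \ref{prop:aux} with $W=\F(\varepsilon\chi)$. Put $\tilde\Sigma=\Sigma\cup R$, and let $1+t$ generate $\Delta=\Gal(k'/k)$. Below, ``bounded'' means bounded independently of $m$.

Let $\tilde H=\Gal(K^+k'/k)\subset H\times\Delta$, and let $\tilde A\subset A\times\Delta$ be the inverse image of $A$. Then $\tilde A$ is abelian and $\tilde H/\tilde A=Q$. We form $\tau$ for $(\tilde H,\tilde A)$ and regard its values as having coefficients in $A\times\Delta$.

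Apply Proposition \ref{prop:pres} to $Kk'/k$, with both sets equal to $\tilde\Sigma$ and with $v_0$ finite. We obtain a matrix $\tilde h$ and a function $\tilde f$ on characters of $\tilde H$. Under $j\mapsto-1$, the $n$ columns of $\tilde h$ at the infinite places become divisible by $2$. Dividing them by $2$ gives a matrix $h'$ over $\Z_p[\tilde H]$ with
\[
\delta\,\tilde\Theta=\tilde f\cdot\nr(h'),
\]
where $\delta$, the image of $\delta_T$, is the reduced norm of an element of $\Z_p[\tilde H]$. Choose $b$ as above and prime to the integer $N_0$ for $\tilde H$. Lemmas \ref{lem:det} and \ref{lem:eis} give
\begin{equation}\label{eq:d}
d:=\beta_b\,\tau(\nr h')\in\cB[\Delta],\qquad d\cdot\tau(\tilde f)\in\cB[\Delta].
\end{equation}

\emph{Step 2: the image of $d$ modulo $\mathfrak m$.} We claim that the image of $d$ in $\F[\Delta]=\F[t]/(t^{p^m})$ is a unit times a bounded power of $t$. Define $\rho:\tilde H\to\F[\Delta]^\times$ by $\rho(g)=\chi(g)\,g|_{k'}$.

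The image of $\beta_b$ is $1-\rho(\sigma_b)^{-1}$. By the choice of $c_0$, it is a unit times $t^i$ with $i<p^{c_0}$. We have $\rho(\ver g)=\rho(g)^{|Q|}$ for $g\in\tilde H$, and $|Q|$ is a power of $p$. So the image of $\tau(\nr h')$ is $(\det\rho(h'))^{|Q|}$. By the Smith normal form, it remains to bound the dimension of the cokernel of $\rho(h')$.

Let $L=K^Pk'$, so that $\Gal(L/k)=C\times\Delta\times\langle j\rangle$. By (C2), the image of $\tilde h$ presents $\Z_p\otimes\nabla(L)$. Let $\nabla^0$ be the kernel of the map from this module to $\bigoplus_{v\mid\infty}\Z_p\otimes Y_v$. It consists of the classes of the vectors whose coordinates at the infinite places are divisible by $1-j$. Setting $j=-1$ and halving these coordinates, we see that the cokernel of $\rho(h')$ is a quotient of $\F\otimes\nabla^0$ on which $\Gal(L/k')$ acts through $\varepsilon\chi$.

By (C1), $\nabla^0$ has a filtration with three graded pieces. They are the $p$-completions of
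\begin{itemize}
\item a quotient of the product of the multiplicative groups of the residue fields above $T$,
\item the class group $Cl_{\tilde\Sigma}(L)$,
\item a subgroup of the free abelian group on the finite places above $\tilde\Sigma$.
\end{itemize}
The first and third have at most $2|C|B$ generators each. The relevant quotient of the second is dual to
\[
\Hom_{\Gal(L/k')}(Cl_{\tilde\Sigma}(L),W)\subset\cS(L,\tilde\Sigma)^{\Gal(L/k')} .
\]
Every subgroup of $C\times\langle j\rangle$ has cohomology of dimension at most $1$ in each degree, with coefficients in $W$. So global and local inflation-restriction bound the dimension of the last space by $\dim\cS(k',\tilde\Sigma)+B+1\le2B+1$. This proves the claim.

\emph{Step 3: division by $d$.} By (\ref{eq:ab}), $\tau(\tilde f)\in\cG[\Delta]$. Let $x$ be its class in $\mathcal D[\Delta]$. Then $dx=0$ by (\ref{eq:d}). By Step 2, a bounded power of $t$ lies in the ideal $(d,\mathfrak m)$ of $\cB[\Delta]$. A fixed power of $\mathfrak m$ kills $\mathcal D$. Hence $t^lx=0$ for some $l$ independent of $m$.

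Choose $e$, depending only on $l$ and $\nu$, such that $(1+t)^{p^e}-1\in(p^\nu,t^l)$. Then $x$ is fixed by $\Delta^{p^e}$, so the sum of its coefficients lies in $p^{m-e}\mathcal D$. This is zero for $m\ge e+\nu$. That sum is the class of $\tau(f')$, where $f'$ is the deflation of $\tilde f$ to $H$. By (C4), $f'$ and $f$ have the same class, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:etnc}}
We recall the integral logarithm of Oliver and Taylor. Let $O$ be the ring of integers of a finite unramified extension of $\Q_p$, let $P$ be a finite $p$-group, and let $\Conj(P)$ be its set of conjugacy classes. For $u\in O[P]^\times$, define $\log u\in\Q\otimes O[\Conj(P)]$ by $\chi(\log u)=\log\nr(u)(\chi)$. Let $\Phi$ be the Frobenius-semilinear map induced by $g\mapsto g^p$, and put $\mathcal L(u)=(1-\Phi/p)\log u$. The following hold for every $p$ \cite[Theorems 6.2, 6.6 and 7.3]{Ol}.
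\begin{description}
\item[(L1)] $\mathcal L(u)\in O[\Conj(P)]$.
\item[(L2)] The image of $\mathcal L$ contains the kernel of $O[\Conj(P)]\to O[P^{ab}]$.
\item[(L3)] If $\mathcal L(u)=0$, then $\nr(u)=\nr(\xi g)$ for a root of unity $\xi\in O$ and some $g\in P$.
\end{description}
If $z$ is central of order $p$, then $\Phi$ factors through $P/\langle z\rangle$. Hence
\begin{equation}\label{eq:log}
\mathcal L(u)=\log u\quad\text{if $\nr(u)$ has trivial deflation to $P/\langle z\rangle$.}
\end{equation}
For $H=C\times P$ the ring $\Z_p[H]$ is a product of rings $O[P]$, and we apply these facts to each factor.

\medskip\noindent
\textbf{Case I: $H=C\times P$ is $p$-elementary.} We use induction on $|H|$, over all base fields. If $P$ is abelian, apply (\ref{eq:ab}). Otherwise choose a central element $z\in[P,P]$ of order $p$. By induction, and by lifting units, we may assume that
\begin{equation}\label{eq:norm}
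f\text{ has trivial deflation to }H/\langle z\rangle .
\end{equation}

Suppose that $U\supset C\langle z\rangle$ is normal in a subgroup $U'$. Apply Proposition \ref{prop:cong} to $U'/[U,U]$ with $A=U^{ab}$. For $V\ne1$ the transfer sends $z$ to $z^{|V|}=1$, so the $V$-component of $\tau(f)$ is $1$ by (\ref{eq:norm}). Lemma \ref{lem:B} (2), applied to $\tau(f)-1$, gives
\begin{equation}\label{eq:tr}
f_U\in1+\Tr_{U'/U}\Z_p[U^{ab}].
\end{equation}

Define $\lambda\in\Q_p[\Conj(H)]$ by $\chi(\lambda)=\log f(\chi)$. Define $\lambda^U$ in the same way for the restriction of $f$ to a subgroup $U$. By the formula for induced characters, the coefficients at $g\in U$ satisfy
\[
|C_U(g)|\,\lambda^U_g=|C_H(g)|\,\lambda_g,
\]
where $C_U(g)$ and $C_H(g)$ are the centralizers.

If $g$ is not central, take $U=C_H(g)$. By induction, (L1) and (\ref{eq:log}), $\lambda^U$ is integral, and so $\lambda_g\in\Z_p$. If $g$ is central, take for $U$ the center of $H$ and $U'=H$. Then (\ref{eq:tr}) gives $\lambda^U=\log f_U\in[H:U]\Z_p[U]$, and again $\lambda_g\in\Z_p$.

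Thus $\lambda$ is integral. It maps to zero modulo $z$, hence also in $\Z_p[H^{ab}]$. By (L2), $\lambda=\mathcal L(u)$ for some $u\in\Z_p[H]^\times$. By (L3) for $H/\langle z\rangle$, we may multiply $u$ by elements $\xi g$ so that $\nr(u)$ has trivial deflation to $H/\langle z\rangle$. Then $\log u=\lambda$ by (\ref{eq:log}). Replace $f$ by $f/\nr(u)$. Now (\ref{eq:norm}) and (\ref{eq:tr}) still hold, and the values of $f$ are roots of unity.

We show that $f=1$. Every irreducible character of $H$ is induced from a linear character of a subgroup $U$ containing the center. So it suffices to prove $f_U=1$ for such $U$. For $U=H$ this follows from (\ref{eq:norm}). Otherwise choose $U'\supset U$ with $[U':U]=p$. By (L3) and (\ref{eq:norm}), each component of the torsion unit $f_U$ is a power $z^i$. By (\ref{eq:tr}), $z^i-1$ is a trace, so its coefficient at the identity is divisible by $p$. Hence $z^i=1$ in $U^{ab}$.

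\medskip\noindent
\textbf{Case II: $H$ is arbitrary.} This is a standard reduction. The kernel of the decomposition map is generated by the elements $\Ind_U^H(\psi-\psi')$, with $\psi$ and $\psi'$ linear and congruent modulo the maximal ideal \cite[Proposition 1.8]{De}. By (\ref{eq:ab}), the reduction of $f$ therefore comes from a Galois equivariant function on the simple $\overline\F_p[H]$-modules. The semisimple quotient of $\F_p[H]$ is a product of matrix rings over finite fields, so this function is the determinant of a unit. Dividing by the reduced norm of a lift, we may assume that the values of $f$ are principal units.

Let $O$ be unramified and contain the $|H|$-th roots of unity of order prime to $p$. By the Witt--Berman theorem \cite[\S12.6]{Se}, some integer $a$ prime to $p$ can be written as $\sum_U\Ind_U^H\xi_U$. Here the $U$ are $p$-elementary, and each $\xi_U$ is a difference of characters of $O[U]$-lattices. By Case I, the restriction of $f$ to $U$ is $\nr(u_U)$ for a unit $u_U$. Hence
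\[
f(\chi)^a=\prod_U\nr(u_U)(\xi_U\cdot\Res_U\chi).
\]

If $r:U\to GL_d(O)$ has character $\xi$ and $u=\sum c_gg$ is a unit, then $\chi\mapsto\nr(u)(\xi\cdot\Res_U\chi)$ is the reduced norm of $\sum c_gr(g)g\in GL_d(O[H])$. So $f^a$ lies in the compact group $\nr(O[H]^\times)$. So does $f$, since it is a limit of powers of $f^a$. Finally, by Taylor's fixed point theorem \cite[Chapter 8]{Tay}, the Galois invariant elements of $\nr(O[H]^\times)$ lie in $\nr(\Z_p[H]^\times)$. \qed

\section{Statement and proof of the main theorems}\label{sec:main}

\subsection{The general annihilation theorem}
Let $K/k$ again be any finite Galois extension, and fix $v_0\in S$. For $v\in(S\cup S_{ram})\setminus\{v_0\}$ put
\[
\fw_v=\begin{cases}J(G_v)&\text{if }v\in S,\\ J(I_v)+\Z_p[G]a_v&\text{if }v\notin S.\end{cases}
\]
Call a square matrix over $\Q_p[G]$ \emph{admissible} if these places can be assigned to distinct columns, none of them the first, so that the column of $v$ has entries in $\fw_v$ and all other columns have entries in $\Z_p[G]$. With $M$ running over the admissible matrices, define
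\begin{align*}
\cI_S&=\langle\nr(M)\rangle_{\zeta(\Z_p[G])},\\
\cH_S&=\{x\in\Q_p[G]\mid\text{the first row of $xM^*$ has entries in $\Z_p[G]$ for all $M$}\}.
\end{align*}
Both modules are stable under multiplication by reduced norms of integral matrices, as one sees by adding a diagonal block. If $G$ is abelian, then $\cI_S=\prod_v\fw_v$ and $\cH_S=\{x\mid x\cI_S\subset\Z_p[G]\}$.

For a fractional ideal $\fA$ of $K$, let $u_\fA\in\Q\otimes K^\times$ be an element with divisor $\fA$. Since $\theta_S$ kills $\Q\otimes E_S$, the element $\theta_Su_\fA$ does not depend on this choice.

\begin{thm}\label{thm:main}
We have $\theta_S^T\in\cI_S$. For every $x\in\cH_S$ we have $x\theta_S^T\in\Z_p[G]$, and
\[
x\theta_S^Tu_\fA\in\Z_p\otimes K_T^\times
\]
for every fractional ideal $\fA$ prime to $T$. In particular, $x\theta_S^T$ annihilates $\Z_p\otimes Cl^T(K)$.
\end{thm}

\begin{proof}
By the Chebotarev density theorem we can write $\fA=\beta\mathfrak P$, where $\beta\in K_T^\times$ and $\mathfrak P$ lies above a prime $\mathfrak p\notin S\cup T$ which splits completely in $K$. Apply Proposition \ref{prop:pres} with $\Sigma=S\cup S_{ram}\cup\{\mathfrak p\}$. Take $\mathfrak P$ as the chosen place above $\mathfrak p$, and put the coordinate of $\mathfrak p$ first. As $a_{\mathfrak p}=1$, the matrix $h_S$ is admissible. By Theorem \ref{thm:etnc} we may assume $\nr(h_S)=\theta_S^T$. So $\theta_S^T\in\cI_S$.

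The element $x\theta_S^T$ is the product of the first row of $xh_S^*$ and the first column of $h_S$. Hence it is integral.

By Proposition \ref{prop:pres} (2), $u_{\mathfrak P}h_S=(1,0,\dots,0)$. Therefore $x\theta_S^Tu_{\mathfrak P}=xu_{\mathfrak P}h_Sh_S^*$ is the first row of $xh_S^*$. It lies in $F^0$ and is killed by $h$, so it belongs to $\Z_p\otimes E_\Sigma^T$. Adding $x\theta_S^T\beta$ gives the result.
\end{proof}

\subsection{Explicit elements of $\cH_S$}
If $I_v$ is not normal, there may be no order containing both $\Z_p[G]$ and $e_v$. The next lemma shows that a projectivity condition is enough.

\begin{lem}\label{lem:order}
Let $\Lambda\supset\Z_p[G]$ be an order in $\Q_p[G]$ such that $\Lambda e_v$ is a projective $\Lambda$-module for all $v\notin S$. For every admissible $M$ there is a matrix $M'$ over $\Lambda$ such that $\nr(M')=\nr(M)$ and the first rows of $M'^*$ and $M^*$ agree.
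\end{lem}

\begin{proof}
Fix $v\in S_{ram}\setminus S$ and write $e=e_v$ and $\phi=\phi_v$. The surjection $\Lambda\to\Lambda e$ splits, so its kernel is $\Lambda(1-e')$ for an idempotent $e'\in\Lambda$. Then $1-e$ and $1-e'$ generate the same left ideal of $\Q_p[G]$. This means $ee'=e'$ and $e'e=e$.

Put $y=\phi^{-1}(e-e')$ and $c_v=1-y$. We have $ey=y$ and $ye=0$. So $y^2=0$ and $\nr(c_v)=1$. Moreover
\[
J(I_v)c_v=J(I_v),\qquad a_vc_v=1-\phi^{-1}(1-e')\in\Lambda .
\]
Hence $\fw_vc_v\subset\Lambda$. Let $D$ be the diagonal matrix with entry $c_v$ in the column of each such $v$ and $1$ elsewhere. Then $M'=MD$ has entries in $\Lambda$ and $M'^*=D^{-1}M^*$.
\end{proof}

The next lemma is related to the result $|G'|\in\cH(\Z[G])$ of \cite{EN}.

\begin{lem}\label{lem:hered}
Let $N$ be a normal subgroup with $G/N$ abelian. There is an order $\Lambda\supset\Z_p[G]$ such that
\begin{description}
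\item[(1)] $\Lambda e_v$ is projective whenever $I_v\subset N$,
\item[(2)] $\fF(\Z_p[N])\Lambda\subset\Z_p[G]$,
\item[(3)] $M^*$ has entries in $\Lambda$ for every square matrix $M$ over $\Lambda$.
\end{description}
\end{lem}

\begin{proof}
Start from $\Z_p[N]$ and repeatedly replace an order by the left order of its radical. This process stops at a hereditary order $\fh$ \cite[\S39]{Re}, which is stable under conjugation by $G$. Put $\Lambda=\bigoplus_{g\in G/N}\fh g$. Then (1) holds because $\Lambda e_v=\Lambda\otimes_\fh\fh e_v$. Also (2) holds because $\fh$ lies in a maximal order of $\Q_p[N]$.

We claim that $\Lambda$ contains every $y\in\zeta(\Q_p[G])$ which is integral over $\Z_p$ and supported on one coset $Ng$. Indeed, $c=yg^{-1}\in\Q_p[N]$ is integral and satisfies $c\fh=\fh c$. So in each simple factor of $\Q_p[N]$, the element $c$ is zero or invertible. The $\fh$-lattices in the simple module form a decreasing chain $(L_i)_{i\in\Z}$, and the factor of $\fh$ consists of the elements preserving every $L_i$ \cite[\S39]{Re}. An invertible $c$ permutes this chain, so $cL_i=L_{i+s}$ for some $s$. Integrality forces $s\ge0$. Hence $c\in\fh$, which proves the claim.

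Let $y$ be a coefficient of the polynomial $\nr(1-XM)$. Write $y=\sum_{a\in G/N}y_a$ with $y_a$ supported on the coset $a$. Each $y_a$ is central, since $G/N$ is abelian. Realize an irreducible character $\chi$ on a $\Lambda$-stable lattice. Sending $\xi\in\fh g$ to $\rho_\chi(\xi)\cdot gN$ defines a ring homomorphism
\[
\tilde\rho:\Lambda\to M_{\chi(1)}(\overline\Z_p[G/N]).
\]
Let $\tilde y\in\overline\Z_p[G/N]$ be the corresponding coefficient of $\det(1-X\tilde\rho(M))$. For every character $\psi$ of $G/N$,
\[
\psi(\tilde y)=y(\chi\psi)=\sum_a\psi(a)y_a(\chi).
\]
So the $y_a(\chi)$ are the coefficients of $\tilde y$, and they are integral. By the claim, $y\in\Lambda$.

The central idempotent attached to all irreducible characters of a given degree is invariant under twisting by characters of $G/N$. So it is supported on $N$ and also lies in $\Lambda$. On the factor it cuts out, the Cayley--Hamilton theorem writes $M^*$ as a polynomial in $M$ whose coefficients are, up to sign, the elements $y$. This proves (3).
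\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:N}]
By Lemmas \ref{lem:order} and \ref{lem:hered}, $\fF(\Z[N])\subset\cH_S$ for every $p$. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
In case (1) put $(\cI,\cH)=(\zeta(\Lambda'),\fF(\Z[G]))$. In cases (2) and (3) put $(\cI,\cH)=(\cI(\fo[G]),\cH(\fo[G]))$, with $\fo=\Z_p$ and $\fo=\Z$ respectively.

In case (1), Lemma \ref{lem:order} applies to $\Z_p\otimes\Lambda'$, which is hereditary. In cases (2) and (3) it applies to $\Z_p[G]$, which contains $e_v$ for $v\notin S$. So at every relevant prime we have $\cI_S\subset\Z_p\cI$ and $\cH\subset\cH_S$.

In cases (2) and (3) we have $|S|\ge2$, so $\theta_S^-=\theta_S$. In case (1), both $\cI$ and $\cH$ are stable under $\frac{1-j}2$. So Theorem \ref{thm:main} can be applied with $\theta_S^-$ in place of $\theta_S$. This proves the Brumer statements.

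We prove the Brumer--Stark statements over $\Z$. The proof of the $p$-part is the same, with only one prime. Let $x\in\cH$, let $\fA$ be a fractional ideal, and put $\xi=x\theta_S^-u_\fA$. Then $(1+j)\xi=0$. If $T$ is prime to $\fA$, Theorem \ref{thm:main} gives $\delta_T\xi\in K_T^\times$. This element is an anti-unit, since $K_T^\times$ is torsion free.

Given $p$, by \cite[IV.1.1]{Ta} there is a completely split prime $v$, prime to $\fA$, such that $Hyp(S,\{v\})$ holds and $c=|\mu(K)|/(1-Nv)\in\Z_p^\times$. Then $\omega_K=\nr(c)\delta_{\{v\}}$. So $\omega_K\theta_S^-\in\Z_p\cI$. Applying Theorem \ref{thm:main} to $\nr(c)x$, we also find that $\omega_K\xi$ lies in the $\Z_p$-span of the anti-units. As $p$ is arbitrary, $\omega_K\theta_S^-\in\cI$, and $\omega_K\xi$ is the image of an anti-unit $\alpha$. Its divisor is $\fA^{x\omega_K\theta_S^-}$.

Suppose that $Hyp(S\cup S_\alpha,T)$ holds. Since $\omega_K$ is invertible in $\Q[G]$, the part of $\fA$ above $T$ is killed by $x\theta_S^-$. Removing this part does not change $\xi$, because the divisor map is injective on the minus part of $\Q\otimes K^\times$. So $\alpha_T=\delta_T\xi$ lies in $K_T^\times$, and its divisor is supported above $S_\alpha$.

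Let $z\in\cH$ and $v\in T$. By the adjoint identity, the central element $z\delta_T$ lies in $\Z[G](1-Nv\,\phi_v^{-1})$. So it annihilates $(\mathcal O_K/v\mathcal O_K)^\times$. Hence $\alpha^{z\delta_T}$ and $\alpha_T^{z\omega_K}$ both lie in $K_T^\times$. They have the same image in $\Q\otimes K^\times$, so they are equal.
\end{proof}

\begin{rem}
Let $K/k$ be CM, and suppose that there are $b\ge1$ infinite places other than $v_0$. Their columns in an admissible matrix $M$ are divisible by $1-j$. Remove this factor from all but one of them, to get a matrix $M_1$. Since $\nr(1-j)^b=\nr(2)^{b-1}\nr(1-j)$, both $\nr(M)$ and the first row of $M^*$ are $\nr(2)^{b-1}$ times those for $M_1$. The proof of Lemma \ref{lem:order} applies to $M_1$. So Theorems \ref{thm:N} and \ref{thm:conj} remain true with $\theta_S$ replaced by $\theta_S/\nr(2)^{b-1}$. For abelian $G$, this is the extra power of $2$ in \cite[\S1.1]{DKS}.
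\end{rem}

\subsection{Fitting invariants}\label{sec:fitt}
Following \cite{BKS}, let $\Sel_S^T(K)$ be the cokernel of the map
\[
\prod_{w'}\Z\to\Hom(K_T^\times,\Z),\qquad(n_{w'})\mapsto\sum n_{w'}\ord_{w'},
\]
where $w'$ runs over the primes not above $S\cup T$. We regard it as a right $G$-module.

For a finitely generated right $\Z_p[G]$-module $\mathcal M$, let $\Fitt^{\max}(\mathcal M)$ be the $\zeta(\Z_p[G])$-span of the elements $\nr(Y)$, where $Y$ is a square matrix whose columns lie in the kernel of some surjection $\Z_p[G]^d\to\mathcal M$ (cf. \cite{JN13}).

For finite $v$ put
\[
\mathfrak u_v=N_{I_v}\Z_p[G]+(1-\phi_v^{-1}e_v)\Z_p[G].
\]
This is $\Z_p[G]$ when $v$ is unramified. Consider the square matrices which have one row with entries in $\mathfrak u_v$ for each $v\in S_{ram}\setminus S$, these rows being distinct, and all other entries in $\Z_p[G]$. Let $\cU_S$ be the $\zeta(\Z_p[G])$-span of their reduced norms. For abelian $G$ this is Sinnott's module $\prod_v\mathfrak u_v$.

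\begin{proof}[Proof of Theorem \ref{thm:fitt}]
Choose $\Sigma\supset S\cup S_{ram}$ with $Cl_\Sigma^T(K)=0$. Then $\Sel_S^T(K)$ is the quotient of $\Hom(E_\Sigma^T,\Z)$ by the valuations above $\Sigma\setminus S$. Choose $h$ and $h_S$ with $\nr(h_S)=\theta_S^T$.

The cokernel $\Z_p\otimes X_\Sigma$ of $h$ is torsion free. So $\Hom(E_\Sigma^T,\Z_p)=\Hom_G(E_\Sigma^T,\Z_p[G])$ is the module of column vectors modulo the columns of $h$. By Proposition \ref{prop:pres} (2), $\ord_w$ corresponds to the column $m_vN_{I_v}$, while $h_v=m_v(1-\phi_v^{-1}e_v)$.

Hence the relations in this presentation of $\Z_p\otimes\Sel_S^T(K)$ are exactly the columns $h_Sy$, where $y_v\in\mathfrak u_v$ for $v\in\Sigma\setminus S$ and the other coordinates of $y$ are integral. This description persists when we add generators mapping to zero and extend $h_S$ by an identity block. Together, these presentations contribute $\theta_S^T\cU_S$.

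Any other presentation becomes isomorphic to one of these after adding generators mapping to zero. Such an isomorphism multiplies reduced norms by the reduced norm of a unit, which preserves $\cU_S$.
\end{proof}

\section{CM-extensions with group $\Z/2\Z\times P$}
Let $p$ be odd, and let $K/k$ be a CM-extension with group $G=\langle j\rangle\times P$, where $P$ is a $p$-group. Let $\varepsilon$ now be the quadratic character of $K^P/k$.

\subsection{Omitting an inert prime}
The ramification condition in Theorem \ref{thm:conj} (2) is needed.

\begin{prop}\label{prop:sharp}
Suppose that $S_{ram}\setminus S$ consists of one prime $v$, which is inert in $K^P$, and that $\theta^T_{S\cup\{v\}}(\varepsilon)\in\Z_p^\times$. Then $\theta_S^T\notin\cI(\Z_p[G])$.
\end{prop}

\begin{proof}
Let $\chi$ be an irreducible character of $P$. Its degree is a power of $p$, and its composition factors modulo $p$ are trivial. So $y(\chi\varepsilon)\equiv y(\varepsilon)$ modulo the maximal ideal of $\overline\Z_p$ for every $y\in\cI(\Z_p[G])$. By Theorem \ref{thm:conj}, this applies to $\theta^T_{S\cup\{v\}}$. The Euler factor at $v$ gives
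\[
\theta^T_{S\cup\{v\}}(\chi\varepsilon)\equiv2^{d(\chi)}\theta_S^T(\chi\varepsilon),
\]
where $d(\chi)$ is the dimension of the $I_v$-invariants of $\rho_\chi$. If $\theta_S^T\in\cI(\Z_p[G])$, it follows that $2^{d(\chi)}\equiv2$ for all $\chi$.

Let $N$ be maximal among the normal subgroups of $P$ not containing $I_v$. The image of $I_v$ in $P/N$ is central of order $p$. So some $\chi$ has $d(\chi)=0$, which is a contradiction.
\end{proof}

For instance, let $p=3$ and $k=\Q$, and let $K$ be generated by $\sqrt{-1}$ and the cubic subfield of $\Q(\zeta_7)$. The proposition applies with $S=\{\infty,2\}$, $v=7$ and $T=\{5\}$, since $\theta^T_{S\cup\{7\}}(\varepsilon)=-4$.

\subsection{An example with split primes}
Theorem \ref{thm:main} can give more annihilators than either the weak conjectures or the Fitting invariant. Let $P=\langle\sigma\rangle$ have order $p$, and put $e=\frac1p\sum_{i=0}^{p-1}\sigma^i$. Suppose that $S_{ram}\setminus S$ consists of $t\ge1$ primes, all split in $K^P$. For these primes, $\fw_v=\Z_p[G]e+\Z_p[G](\sigma-1)$. Hence
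\[
(\sigma-1)^{1-t}(1-e)\theta_S^T
\]
lies in $\Z_p[G]$ and annihilates $\Z_p\otimes Cl^T(K)$. Here the inverse of $\sigma-1$ is taken in $\Q_p[G](1-e)$.

On this component, the weak conjectures provide only the multiples of $(\sigma-1)\theta_S^T$, and the elements of $\theta_S^T\cU_S$ project to multiples of $(1-e)\theta_S^T$. For $k=\Q$, annihilators of this kind were constructed from Gauss sums by Greither and Ku\v cera \cite{GK}.

\end{document}
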